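# The three-dimensional rings of finite Cohen–Macaulay type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Auslander and Reiten found two non-Gorenstein three-dimensional rings with only finitely many indecomposable maximal Cohen–Macaulay modules. We prove that, over an algebraically closed field, there are no others. In characteristic zero this completes the classification of three-dimensional singularities of finite Cohen–Macaulay type.

## 1. Introduction

Let $k$ be an algebraically closed field and $(R,\mathfrak m)$ a complete Cohen–Macaulay local $k$-algebra with residue field $k$. The ring $R$ has *finite CM type* if it has finitely many indecomposable maximal Cohen–Macaulay (MCM) modules up to isomorphism.

**Known results.** In characteristic zero these rings are classified in dimension at most two; see [LW]. The Gorenstein ones are the regular rings and the ADE hypersurfaces, by Herzog [He], Buchweitz–Greuel–Schreyer [BGS] and Knörrer [Kn]. In dimension at least three, only two non-Gorenstein examples are known. Both are due to Auslander and Reiten [AR] and have dimension three:

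$$
R_{\rm sc}=k[[y_1,\dots,y_5]]\Big/I_2\begin{pmatrix}y_1&y_2&y_4\\y_2&y_3&y_5\end{pmatrix},
\qquad
R_{\rm ver}=k[[x^2,xy,xz,y^2,yz,z^2]].
$$

They showed that there are no others among scrolls and quotient singularities. Eisenbud and Herzog [EH] settled the standard graded case. The general classification has remained open in every dimension at least three; see [LW, Chapter 16] and the introduction of [To].

**New result.** We settle dimension three, with no assumption on gradings, group actions, multiplicity or characteristic.

**Theorem.** *If $\dim R=3$, and $R$ has finite CM type and is not Gorenstein, then $R\cong R_{\rm sc}$ or $R\cong R_{\rm ver}$.*

Combining this with the results above gives the full list.

**Corollary.** *Let $\operatorname{char}k=0$ and $\dim R=3$. Then $R$ has finite CM type if and only if it is regular, an ADE hypersurface, $R_{\rm sc}$ or $R_{\rm ver}$. In particular, every such ring is quasi-homogeneous and has minimal multiplicity.*

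We do not settle dimensions four and higher.

**Method.** We study the Koszul cycles of the anticanonical module $L=\operatorname{Hom}(\omega,R)$. Certain maps between these cycles have well-defined linear parts; an Ext vanishing used here follows from Sadeghi and Takahashi's extension [ST] of Auslander–Reiten duality to non-Gorenstein rings. The linear parts distinguish infinitely many MCM modules of equal rank unless $L$ has at most three generators. In that case the same modules control the singularities of $\mathbb P(L)$, from which we recover $R$.

We also use Cohen–Macaulay approximation [AB] and Herzog's bounded-syzygy argument [He]. Section 4 is inspired by Beilinson's bundles $\Omega^j(j)$ and by the use of partial resolutions in [KIWY].

## 2. Duality and Koszul cycles

From now on, $R$ satisfies the hypotheses of the Theorem. It has only finitely many MCM modules of any given rank. By [Au], the punctured spectrum $U$ is regular. Thus $R$ is a normal domain, and reflexive modules correspond to vector bundles on $U$.

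Let $\omega$ be the canonical module. Write $M^*=\operatorname{Hom}(M,R)$ and $M^\dagger=\operatorname{Hom}(M,\omega)$, and let $(-)^\vee$ be the Matlis dual. For reflexive $M$, put $H^1(M)=H^1(U,M)$. It vanishes exactly when $M$ is MCM.

For $M$ locally free on $U$ and $N$ MCM, [ST, Theorem 2.8(2)] gives, in dimension three,
$$\operatorname{Ext}^1(M,N)^\vee\cong\operatorname{Ext}^1(M^*,N^\dagger).$$
Taking $N=\omega$, we obtain for reflexive $M$
$$\operatorname{Ext}^1(M^*,R)\cong\operatorname{Ext}^1(M,\omega)^\vee\cong H^1(M).\tag{1}$$
The second isomorphism is local duality and is natural in $M$.

Regard $L=\omega^*$ as a fractional ideal, with minimal generators $x_0,\dots,x_s$. Since $R$ is not Gorenstein, $s\ge1$. For reflexive $M$, put $M^+=(M\otimes L)^{**}$.

Let $F$ be free on $e_0,\dots,e_s$, and put $V=F/\mathfrak mF=L/\mathfrak mL$. Contraction with $e_a\mapsto x_a$ defines
$$\partial:\Lambda^jF\to\Lambda^{j-1}F\otimes L,\qquad E_j=\ker\partial .$$
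These kernels are reflexive, $E_0=R$, and $E_j=0$ for $j>s$. On $U$ we have $E_j=\Lambda^jE_1$ and exact sequences
$$0\to E_{j+1}\to\Lambda^{j+1}F\xrightarrow{\partial}E_j^+\to0.$$
Consequently
$$H^1(E_{j+1})=E_j^+/\partial(\Lambda^{j+1}F).\tag{2}$$
In particular, $E_1$ is MCM. Taking determinants gives $E_s\cong\omega$, and we identify these two modules. The wedge product then identifies $E_j^\dagger$ with $E_{s-j}$.

For $j\ge1$, the reduction $\Lambda^jV\to\Lambda^{j-1}V\otimes V$ of $\partial$ is injective. Hence
$$E_j\subseteq\mathfrak m\Lambda^jF\qquad(j\ge1).\tag{3}$$

For $p\in F^*$, contraction $\iota_p$ anticommutes with $\partial$, so it maps $E_j$ to $E_{j-1}$. We regard $V^*$ as the $k$-span of the dual basis in $F^*$.

**Lemma 1.** *Let $1\le j\le s$.*

*(a) A functional on $\Lambda^jF$ that vanishes on $E_j$ takes values in $\mathfrak m$.*

*(b) If $j\in\{1,2,s\}$, every functional on $E_j$ extends to $\Lambda^jF$. Hence $E_j^*/\mathfrak mE_j^*=\Lambda^jV^*$.*

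*(c) Every endomorphism of $E_1$ extends to an endomorphism of $F$ that is scalar modulo $\mathfrak m$.*

*(d) If $s\ge2$, every $g:E_2\to E_1$ extends to a map $\Lambda^2F\to F$. Modulo $\mathfrak m$, this map is contraction with a unique $\ell(g)\in V^*$. The map $g\mapsto\ell(g)$ is $R$-linear.*

*Proof.* (a) Write the functional as $w\wedge-$, with $w\in\Lambda^{s+1-j}F$. Over the fraction field one sees that it kills $E_j$ exactly when $w\in E_{s+1-j}$. Now apply (3).

(b) For $j=1,2$, the module $E_{j-1}^\dagger$ is MCM, and its $R$-dual is $E_{j-1}^+$. By (1), $\operatorname{Ext}^1(E_{j-1}^+,R)=0$. The module $\Lambda^jF/E_j$ has finite colength in $E_{j-1}^+$, and $\operatorname{depth}R=3$. Hence $\operatorname{Ext}^1(\Lambda^jF/E_j,R)=0$, so functionals extend.

For $j=s$, the restriction $F\cong(\Lambda^sF)^*\to E_s^*$ has kernel $E_1$ and is onto over $U$. Its image is isomorphic to $L$ and therefore reflexive, so it is onto. The last assertion follows from (a).

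(c) Extend the endomorphism to $G:F\to F$ by (b). It induces multiplication by some $r\in R=\operatorname{End}(L)$ on $L$. Then $G-r$ has image in $E_1\subseteq\mathfrak mF$.

(d) Extend $g$ to $G:\Lambda^2F\to F$. Over $U$, the map $\partial G$ factors through a map $E_1^+\to L$. This is the twist of an element of $E_1^*$, which by (b) equals $-\iota_p$ for some $p\in F^*$. Thus $\partial(G-\iota_p)=0$, and $G\equiv\iota_p\pmod{\mathfrak m}$ by (3). Uniqueness and linearity follow from (a). ∎

## 3. The anticanonical module has at most three generators

Let $z_1,\dots,z_n$ minimally generate $\mathfrak m$. Let $\mathbb P^s_k$ be the space of lines in $V^*$, and represent each closed point by a vector $q$. Put $I_q=q(E_1)\subseteq\mathfrak m$. Define a reflexive module $K_q$ by
$$0\to K_q\to E_1\oplus R^n\longrightarrow\mathfrak m\to0,\qquad (e,v)\mapsto q(e)-\sum z_iv_i.\tag{4}$$
Then $H^1(K_q)=k$, so $\operatorname{Ext}^1(K_q,\omega)=k$. Take a nonsplit extension
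$$0\to\omega\to X_q\to K_q\to0.\tag{5}$$
Applying $\operatorname{Hom}(-,\omega)$ shows that $X_q$ is MCM and that restriction $X_q^\dagger\to\omega^\dagger=R$ has image $\mathfrak m$. All the $X_q$ have rank $n+s$. **They therefore fall into finitely many isomorphism classes.**

Let $\pi_q:X_q\to E_1$ be the projection. By (4),
$$\iota_q\pi_q\in\mathfrak mX_q^*.\tag{6}$$

**Proposition 2.** *We have $s\le2$.*

*Proof.* Suppose $s\ge3$. Let $\Sigma\subseteq\mathbb P^s_k$ be the set of closed points of the blow-up $\operatorname{Proj}\bigoplus_{i\ge0}L^i$. This set is infinite. Otherwise the blow-up would be finite and birational over the normal ring $R$, so it would be an isomorphism and $L$ would be principal.

Each $q\in\Sigma$ extends to a ring homomorphism $\bigoplus L^i/\mathfrak mL^i\to k$. Therefore, for $l_a\in L$,
$$\sum x_al_a=0\quad\Longrightarrow\quad\sum q(x_a)q(l_a)=0.\tag{7}$$

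Also $I_q\ne\mathfrak m$ for $q\in\Sigma$. To see this, choose the basis so that $q=e_0^*$, and let $(\mathcal O,\mathfrak n)$ be the local ring of the blow-up at $q$. For $t=\sum t_ae_a\in E_1$, we have
$$q(t)=-\sum_{a>0}t_ax_a/x_0\in\mathfrak m\mathfrak n.$$
If $I_q=\mathfrak m$, Nakayama's lemma would give $\mathfrak m\mathcal O=0$, which is false.

*Step 1: for $q\in\Sigma$, the map $(\iota_q,0):E_2\to K_q$ lifts to a map $f_q:E_2\to X_q$.*

By local duality it suffices to show that $H^1(E_2)\to H^1(K_q)$ is zero. The module $K_q$ is the kernel of
$$\delta:F\oplus R^n\to L\oplus R,\qquad (e,v)\mapsto\Big(\partial e,\ q(e)-\sum z_iv_i\Big).$$
This map is onto over $U$. So $H^1(K_q)=\operatorname{coker}\delta$, which is identified with $k$ by $(l,r)\mapsto q(l)-\bar r$.

For $u\in\Lambda^2F$ we have $\delta(\iota_qu,0)=(-\iota_q\partial u,0)$. Hence, under (2), the class of $\sum e_a\otimes l_a\in E_1^+$ maps to $-\sum q(x_a)q(l_a)$. This is zero by (7).

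*Step 2: for every $\varphi\in X_q^*$, the functional $\varphi f_q\iota_q$ on $E_3$ extends to a functional on $\Lambda^3F$ with values in $\mathfrak m$.*

Since $\iota_q^2=0$, the map $f_q\iota_q$ lands in the submodule $\omega=E_s$ of $X_q$. It therefore equals $w\wedge-$ for some $w\in E_{s-3}$. By Lemma 1(b), $\varphi|_\omega$ extends to $\Lambda^sF$. So it suffices to prove $w\in\mathfrak m\Lambda^{s-3}F$. For $s\ge4$ this is (3).

Let $s=3$, so that $w\in R$. Given $z\in\mathfrak m$, choose $\psi\in X_q^\dagger$ restricting to multiplication by $z$ on $\omega$. Write $\psi f_q=t\wedge-$ with $t\in E_1$. For $u\in E_3$ we have $t\wedge u=0$, and hence
$$zwu=t\wedge\iota_qu=q(t)u.$$
Thus $w\mathfrak m\subseteq I_q\ne\mathfrak m$, so $w\in\mathfrak m$.

*Step 3: the contradiction.*

Some module $X$ is isomorphic to $X_q$ for infinitely many $q\in\Sigma$. For these $q$, transport $\pi_q$ and $f_q$ to $X$. Put $\ell=\ell(\pi_qf_{q'})$.

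By (6) and Lemma 1, $\iota_q\iota_\ell=0$ on $\Lambda^2V$, so $\ell\in kq$. Next apply Step 2, for $q'$, to the coordinates of $\pi_q:X\to E_1\subseteq F$. With Lemma 1(a), this gives $\iota_\ell\iota_{q'}=0$ on $\Lambda^3V$, so $\ell\in kq'$. Since $\pi_qf_q=\iota_q$, we obtain
$$\ell(\pi_qf_{q'})=\begin{cases}q&q=q',\\0&q\ne q'.\end{cases}$$
Thus infinitely many $\pi_q$ are linearly independent in the finite-dimensional space $\operatorname{Hom}(X,E_1)\otimes k$. This is impossible. ∎

## 4. The singularities of $\mathbb P(L)$

Now $s\in\{1,2\}$. Each nonzero $E_j$ is $R$, $E_1$ or $\omega$, and so is MCM.

Let $P=\mathbb P^s_R$, with coordinates $T_0,\dots,T_s$. Put $\tau=\sum T_ae_a^*$ and $\iota=\iota_\tau$. Let
$$W=\mathbb P(L)\subseteq P$$
be the subscheme defined by the linear forms $\iota(t)$, for $t\in E_1$. By (3), its scheme-theoretic closed fibre is $Z=\mathbb P^s_k$. Over $U$, the scheme $W$ is isomorphic to $U$, and is the zero scheme of a regular section of $E_1^*\otimes\mathcal O_P(1)$.

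We use the following consequence of the fact that reflexive modules have depth at least two.

**(A)** Let $0\to C_2\to C_1\to C_0$ be a complex of sheaves of the form $M\otimes_R\mathcal O_P(i)$, with $M$ reflexive. If it is exact over $U$, then it is exact.

Indeed, these sheaves are torsion-free, and local sections of $C_2$ extend across $Z$.

By (A), the Koszul complex
$$0\to E_s\otimes\mathcal O_P(-s)\xrightarrow{\iota}\cdots\xrightarrow{\iota}\mathcal O_P\to\mathcal O_W\to0\tag{8}$$
is exact. The resolving terms are MCM on $P$, so
$$\operatorname{depth}\mathcal O_{W,p}\ge\dim\mathcal O_{P,p}-s.$$
The right side is positive for all $p\in Z$, so $W$ has no associated point in $Z$. Hence $W$ is integral, birational to $\operatorname{Spec}R$, and Cohen–Macaulay of dimension three.

For reflexive $M$, let $C(M)$ be the complex
$$\operatorname{Hom}(E_0,M)\otimes\mathcal O_P(-s)\to\cdots\to\operatorname{Hom}(E_s,M)\otimes\mathcal O_P,$$
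with differential $\varphi\mapsto\varphi\iota$. Over $U$ it is a dual Koszul complex tensored with a vector bundle. By (A), it has cohomology only in the last position. Call this cohomology sheaf $\Phi(M)$.

For $t\in E_1$ and $u\in E_s$ we have $\iota(t)u=t\wedge\iota u$. Thus $\iota(t)$ annihilates $\Phi(M)$. So $\Phi(M)$ is an $\mathcal O_W$-module, and its rank is that of $M$. The functor $\Phi$ is additive. It preserves every short exact sequence of reflexive modules on which all the functors $\operatorname{Hom}(E_j,-)$ are exact.

**Lemma 3.** *Each $\Phi(E_j)$ is locally free, and $\Phi(\omega)=\mathcal O_W$. The scheme $W$ is Gorenstein, with $\omega_W=\mathcal O_W(-1)$.*

*Proof.* By (2), $\partial:\Lambda^{j+1}F\to E_j^+$ is onto for $0\le j\le s$. Put $\varepsilon=e_0\wedge\dots\wedge e_s$, so that $\partial\varepsilon$ generates $E_s^+\cong R$. Twisting and evaluating at $\partial\varepsilon$ identifies $\operatorname{Hom}(E_s,E_j)$ with $E_j^+$. Contraction with $\alpha\in\Lambda^{s-j}F^*$ corresponds to $\pm\partial\iota_\alpha\varepsilon$. Hence these contractions generate $\operatorname{Hom}(E_s,E_j)$.

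Contractions with multiples of $\tau$ vanish in $\Phi(E_j)$. We obtain a surjection
$$\Lambda^{s-j}\big((F^*\otimes\mathcal O_W)/\tau\,\mathcal O_W(-1)\big)\to\Phi(E_j).$$
The source is locally free, both sides have rank $\binom sj$, and $W$ is integral. So the map is an isomorphism.

Finally, $\omega_P=\omega\otimes\mathcal O_P(-s-1)$. Computing with the MCM resolution (8) gives
$$\omega_W=\mathcal Ext^s(\mathcal O_W,\omega_P)=\Phi(\omega)(-1)=\mathcal O_W(-1).\qquad∎$$

**Lemma 4.** *For each closed point $q\in Z$, with skyscraper sheaf $k_q$, there are exact sequences*
$$0\to\Phi(K_q)\to\Phi(E_1\oplus R^n)\to\Phi(R)\to k_q\to0,$$
$$0\to\mathcal O_W\to\Phi(X_q)\to\Phi(K_q)\to0.$$

*Proof.* The second comes from (5), because $\operatorname{Ext}^1(E_j,\omega)=0$.

For the first, consider the map $\operatorname{Hom}(E_j,E_1\oplus R^n)\to E_j^*$ induced by (4). Its image is $\mathfrak mE_j^*+\iota_q\operatorname{Hom}(E_j,E_1)$. Its cokernel is $\Lambda^j(V^*/kq)$, by (3) for $j=0$ and by Lemma 1 for $j\ge1$. We obtain an exact sequence of complexes
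$$0\to C(K_q)\to C(E_1\oplus R^n)\to C(R)\to D\to0.$$
Here $D$ has terms $\Lambda^j(V^*/kq)\otimes\mathcal O_Z(j-s)$, and its differential is, up to sign, the wedge product with $\tau$. Thus $D$ is the Koszul resolution of $k_q$ on $Z$. All four complexes have cohomology only in the last position, so their cohomology sheaves form an exact sequence. ∎

**Proposition 5.** *The scheme $W$ has finitely many singular closed points, and each has embedding dimension four.*

*Proof.* By Lemmas 3 and 4, $\Phi(X_q)$ has infinite projective dimension at a closed point $p$ exactly when $p=q$ and $W$ is singular at $q$. Distinct singular points therefore give non-isomorphic modules $X_q$. This proves finiteness.

For an MCM module $M$, generators of the modules $\operatorname{Hom}(E_j,M)$ give an exact sequence
$$0\to M'\to G\to M\to0.$$
Here $G$ is a sum of copies of the $E_j$, the module $M'$ is MCM, and each $\operatorname{Hom}(E_j,-)$ preserves exactness. So $\Phi(M')$ is locally a syzygy of $\Phi(M)$.

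Let $A$ be the completed local ring of $W$ at $q$. Start from $X_q$ and iterate this construction. By Lemma 4, every syzygy $\Omega_A^ik$ with $i\ge3$ is, up to free summands, of the form $\Phi(M)_q\otimes A$ with $M$ MCM. By finite CM type and the Krull–Schmidt theorem, only finitely many indecomposables occur in these syzygies.

Since $A$ is Gorenstein, the syzygy of a nonfree indecomposable MCM module is again nonfree and indecomposable. Hence the number of summands of $\Omega^i_Ak$ is eventually constant, and the Betti numbers of $k$ over $A$ are bounded. A complete local ring with this property is a hypersurface, by results of Tate and Gulliksen; see [Av, §8.1]. ∎

**Proposition 6.** *We have $s=2$.*

*Proof.* Suppose $s=1$, and choose a regular closed point $q$ of $W$. The quotient of $\mathcal O_{W,q}$ by an affine coordinate of $\mathbb P^1_k$ vanishing at $q$ is $R/I_q$. This coordinate is a regular parameter, because it restricts to one on $Z$. So $R/I_q$ is regular of dimension two. The nonzero ideal $I_q$ is an image of $E_1=\omega$, and hence $I_q\cong\omega$.

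By prime avoidance, lift a regular system of parameters of $R/I_q$ to an $R$-regular sequence $\mathbf a=a_1,a_2$. The one-dimensional ring $\bar R=R/(\mathbf a)$ has canonical module
$$I_q/\mathbf aI_q=I_q/(I_q\cap(\mathbf a))\cong\bar{\mathfrak m}.$$
Thus $\operatorname{End}(\bar{\mathfrak m})=\bar R$. On the other hand,
$$\operatorname{Hom}(\bar{\mathfrak m},\bar R)/\bar R=\operatorname{Ext}^1_{\bar R}(k,\bar R)\ne0.$$
So some map $\bar{\mathfrak m}\to\bar R$ is onto. The canonical module is indecomposable, so it is free. Then $R$ is Gorenstein, a contradiction. ∎

## 5. Recovering the ring

We now have $Z=\mathbb P^2_k$. Put
$$\mathcal I=\mathfrak m\mathcal O_W,\qquad \mathcal N_j=\mathcal I^j/\mathcal I^{j+1},\qquad \mathcal N=\mathcal N_1.$$

**Lemma 7.** *There is an ideal sheaf $J\subseteq\mathcal O_Z$ of finite colength such that $\bigoplus\mathcal N_j\cong\bigoplus J^j(2j)$ as graded algebras.*

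*Proof.* Away from the finitely many singular points, $Z$ is a Cartier divisor. There $\mathcal N$ is invertible, and adjunction gives
$$\mathcal N=\omega_W|_Z\otimes\omega_Z^{-1}=\mathcal O_Z(2).$$

At a singular point, write the completed local ring as $Q/(f)$, with $Q$ regular of dimension four. The smooth surface $Z$ is defined by two regular parameters $v_1,v_2$, so $f=a_1v_1+a_2v_2$. The module $\mathcal N$ is presented by the column $(\bar a_1,\bar a_2)$ over $\bar Q=Q/(v_1,v_2)$. It is invertible off the closed point, so $\bar a_1,\bar a_2$ is a regular sequence. The associated graded ring is therefore
$$\bar Q[Y_1,Y_2]/(\bar a_1Y_1+\bar a_2Y_2),$$
which is the Rees algebra of $(\bar a_1,\bar a_2)$.

Thus all the $\mathcal N_j$ are torsion-free of rank one on $Z$. The inclusion of $\mathcal N$ in its double dual $\mathcal O_Z(2)$ gives the assertion. ∎

Recall that a sheaf $\mathcal G$ on $\mathbb P^2$ is *$0$-regular* if $H^1(\mathcal G(-1))=H^2(\mathcal G(-2))=0$. This is equivalent to having a presentation
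$$\mathcal O(-1)^a\to\mathcal O^c\to\mathcal G\to0.$$
One direction follows from Mumford's regularity theorem. The other follows from right exactness of $H^2$ and the vanishing of $H^2(\mathcal O(-2))$. Consequently, tensor products of $0$-regular sheaves on $\mathbb P^2$ are $0$-regular. So are their quotients by subsheaves of finite length.

**Lemma 8.**

*(a) The map $H^0(W,\mathcal I(i))\to H^0(Z,\mathcal N(i))$ is onto for $i=0,-1$. If $J=\mathcal O_Z$, it is also onto for $i=-2$.*

*(b) Any elements of $\mathfrak m$ whose images span $H^0(\mathcal N)$ generate $\mathfrak m$.*

*Proof.* The ideal of $W$ in $P$ is generated by linear forms with coefficients in $\mathfrak m$. This gives a presentation
$$(E_1/\mathfrak mE_1)\otimes\mathcal O_Z(-1)\to(\mathfrak m/\mathfrak m^2)\otimes\mathcal O_Z\to\mathcal N\to0.$$
So $\mathcal N$ is $0$-regular. The surjections $\mathcal N\otimes\mathcal N_j\to\mathcal N_{j+1}$ have kernels of finite length. Hence every $\mathcal N_j$ is $0$-regular.

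(a) In each of the stated cases, $H^1(\mathcal N_j(i))=0$ for all $j$. The theorem on formal functions gives $H^1(W,\mathcal I^2(i))=0$.

(b) Let $\mathcal K$ be the kernel of $H^0(\mathcal N)\otimes\mathcal O_Z\to\mathcal N$. Then $\mathcal K(1)$ is $0$-regular, so $H^1(\mathcal K\otimes\mathcal N_j)=0$. The map $\mathcal K\otimes\mathcal N_j\to H^0(\mathcal N)\otimes\mathcal N_j$ has a kernel of finite length, so its image also has no $H^1$. It follows that
$$H^0(\mathcal N)\otimes H^0(\mathcal N_j)\to H^0(\mathcal N\otimes\mathcal N_j)\to H^0(\mathcal N_{j+1})$$
is onto. Thus $\bigoplus H^0(\mathcal N_j)$ is generated in degree one.

By normality, $H^0(W,\mathcal O_W)=R$. Put $\mathfrak m_j=H^0(W,\mathcal I^j)$. Then $\mathfrak m_1=\mathfrak m$, and $\mathfrak m_j/\mathfrak m_{j+1}$ embeds in $H^0(\mathcal N_j)$. If $\mathfrak a$ is the ideal generated by the given elements, we obtain $\mathfrak m=\mathfrak a+\mathfrak m_j$ for every $j$.

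Krull's intersection theorem in a local ring of $W$ gives $\bigcap\mathfrak m_j=0$. Since $R$ is complete, Chevalley's theorem gives $\mathfrak m_j\subseteq\mathfrak m^2$ for large $j$. Hence $\mathfrak a=\mathfrak m$. ∎

**Proof of the Theorem.** Let $\lambda$ be the colength of $J$. Since $\mathcal N=J(2)$ is $0$-regular, $h^0(\mathcal N)=6-\lambda$. By Lemma 8,
$$\mathfrak m/\mathfrak m^2\cong H^0(J(2)).\tag{9}$$
As $R$ is not Gorenstein, its embedding dimension is at least five. So $\lambda\le1$.

*Case $\lambda=0$.* Lift $1\in H^0(\mathcal N(-2))$ to $t\in H^0(\mathcal I(-2))$. By (9), the entries of the symmetric matrix $(tT_aT_b)$ generate $\mathfrak m$. Its $2\times2$ minors vanish. This gives a surjection $R_{\rm ver}\to R$.

*Case $\lambda=1$.* Choose coordinates with $J=(T_1,T_2)$. Lift $T_1,T_2\in H^0(\mathcal N(-1))$ to $u_1,u_2\in H^0(\mathcal I(-1))$. By (9), the elements $u_iT_a$ generate $\mathfrak m$, and $u_1T_2-u_2T_1\in\mathfrak m^2$. Write
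$$u_1T_2-u_2T_1=\sum_{i,a}c_{ia}u_iT_a,\qquad c_{ia}\in\mathfrak m.$$
Set $T_1'=T_1+\sum_a c_{2a}T_a$ and $T_2'=T_2-\sum_a c_{1a}T_a$. Then $u_1T_2'=u_2T_1'$. The entries of
$$\begin{pmatrix}u_1T_1'&u_1T_2'&u_1T_0\\u_2T_1'&u_2T_2'&u_2T_0\end{pmatrix}$$
still generate $\mathfrak m$, and its $2\times2$ minors vanish. This gives a surjection $R_{\rm sc}\to R$.

In both cases the source is a three-dimensional domain and $\dim R=3$, so the surjection is an isomorphism. ∎
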